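\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\lb}{\mathbf{l}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\De}{\mathrm{De}}

\title[Linear independence of finite multiple zeta values]
{Exponentially Many Finite Multiple Zeta Values Are Linearly Independent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
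We show that the finite multiple zeta values of weight at most $w$ span a
rational vector space of dimension at least $2^{w/4}/(3w)$, by applying
Siegel's lemma to multiple polylogarithms and proving that their shuffle
product gives a non-degenerate pairing modulo primes. Exponential lower
bounds follow for $p$-adic multiple zeta values with $p$ varying.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The aim of this paper is to limit the number of linear relations which
$p$-adic multiple zeta values, and their reductions modulo $p$, can satisfy
for all large $p$ at once. Many such relations are known, among them the
double shuffle relations of Besser and Furusho~\cite{BF}. The number of
independent values is nevertheless expected to grow exponentially with the
weight. We prove that it does.

An index is a tuple $\kk=(k_1,\ldots,k_d)$ of positive integers. Its weight
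is $|\kk|=k_1+\cdots+k_d$ and its depth is $d$. For a prime $p$ put
\[
\zeta_{<p}(\kk)=\sum_{0<n_1<\cdots<n_d<p}\frac{1}{n_1^{k_1}\cdots n_d^{k_d}}\;,
\]
with $\zeta_{<p}(\emptyset)=1$. The finite multiple zeta value of Kaneko and
Zagier~\cite{KZ} is the element
\[
\zeta_\cA(\kk)=\bigl(\zeta_{<p}(\kk)\bmod p\bigr)_p
\quad\text{of the $\Q$-algebra}\quad
\cA=\prod_p\F_p\Big/\bigoplus_p\F_p\;.
\]
Let $\cZ_w\subset\cA$ be the $\Q$-span of the values of weight $w$. Zagier's
dimension conjecture says that
\begin{equation}\label{zagier}
\sum_{w\geq0}(\dim\cZ_w)\,x^w=\frac{1-x^2}{1-x^2-x^3}\;,
\end{equation}
so that $\dim\cZ_w$ should grow like $(1.3247\ldots)^w$.

This is also a question about the $p$-adic multiple zeta values
$\zeta_p(\kk)$ of Furusho~\cite{F1}. By work of Akagi, Hirose and
Yasuda~\cite{AHY}, Jarossay~\cite{J} and Chatzistamatiou~\cite{C}, the
elements of $\cZ_w$ are reductions of linear combinations of the numbers
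$p^{-w}\zeta_p(\kk)$. Together with the theory of mixed Tate motives
(see~\cite{Y,R}) this shows that \eqref{zagier} holds as an upper bound.

Lower bounds have been much harder to come by. For real zeta values one has
the theorems of Ball and Rivoal~\cite{BR} and Fischler~\cite{Fi}, and for a
fixed prime the theorem of Sprang~\cite{Sp}. These give no information in
$\cA$. It was unknown whether any finite multiple zeta value of positive
weight is non-zero until Matsusaka~\cite{M} recently proved that $\cZ_3$ and
$\cZ_5$ do not both vanish.

Our main result (Theorem~\ref{main}) gives, for every $w\geq1$,
\begin{equation}\label{introbound}
\dim_\Q(\cZ_0+\cZ_1+\cdots+\cZ_w)\ \geq\ \frac{2^{w/4}}{3w}\;.
\end{equation}
It also applies in bounded depth. If one uses only the primes in a set of
upper density $\eta$, the bound is simply multiplied by $\eta$. We deduce that
among any $23$ consecutive weights there is one in which $\dim\cZ_w$ is
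exponentially large (Corollary~\ref{window}), and that values of bounded
depth do not generate the graded algebra $\bigoplus_w\cZ_w$
(Corollary~\ref{depth}). We also obtain lower bounds and a non-vanishing
theorem for $p$-adic multiple zeta values (Corollary~\ref{padic}). We do not
reach \eqref{zagier}: our growth rate is $2^{1/4}=1.189\ldots$.

The idea of the proof is as follows. There are $m=2^a$ multiple
polylogarithms $\Li_\kk(z)$ of weight at most $a$. With so many functions,
Siegel's lemma produces a non-zero combination
\[
F(z)=\sum_\kk P_\kk(z)\Li_\kk(z),\qquad P_\kk\in\Z[z],\quad \deg P_\kk\leq n,
\]
whose polynomials have coefficients of size $e^{O(an)}$ and which vanishes at
$0$ to an order $N$ as large as $\sqrt m\,n$. For $p\leq N$ the coefficient of
$z^{p-1}$ in $z^tF(z)\Li_\lb(z)$ is zero. By the shuffle product formula, this
coefficient is congruent to a linear form in the $\zeta_{<p}(\kk)$ which does
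not depend on $p$. So we have linear forms of small height which vanish modulo
a long range of primes. If the dimension in \eqref{introbound} were small, we
could eliminate all the values except $1$. We would be left with a non-zero
integer too small to be divisible by all these primes.

For the elimination to succeed, $1$ has to lie in the span of the forms, even
though we know almost nothing about $F$. This is the central point, and it is
proved in \S\ref{sec:nondeg} by integration by parts modulo $p$.

The general plan is borrowed from Fischler~\cite{Fi}. For real odd zeta values
he derives a large family of linear forms from one application of Siegel's
lemma, and asks only that $1$ lie in their span. The determinant argument in
\S\ref{sec:nondeg} is a form of Shidlovskii's lemma~\cite{Sh}. The new
ingredients are the use of the whole shuffle algebra to generate the forms and
the replacement of analytic estimates by congruences. Apart from the shuffle
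product formula, the proof of Theorem~\ref{main} quotes only Siegel's lemma
and the prime number theorem.

\section{Unipotent connections and multiple polylogarithms}
\label{sec:unip}

Here we collect some standard facts on the differential equations of multiple
polylogarithms. The proofs are short and we include them.

\begin{defn}
A {\bf nilpotent triple} $(E,X,Y)$ is a finite dimensional $\Q$-vector space
$E$ with two endomorphisms $X$ and $Y$ which are strictly triangular in a
common basis. A subspace of $E$ is {\bf stable} if $X$ and $Y$ preserve it.
The associated operator on $\Q(z)\otimes E$ is
\[
D=z(1-z)\frac{d}{dz}+(1-z)X+zY\;.
\]
\end{defn}

The operator $D$ preserves $\Q[z]\otimes E$ and raises degrees by at most one.

\begin{lem}\label{constant}
Every $\Q(z)$-subspace $M$ of $\Q(z)\otimes E$ with $DM\subset M$ is of the
form $\Q(z)\otimes E'$ for a stable subspace $E'$.
\end{lem}

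\begin{proof}
We may assume $M\neq0$. Choose a complete flag $(E_i)$ such that $X$ and $Y$
map $E_i$ into $E_{i-1}$. Let $i$ be minimal with
$M\cap(\Q(z)\otimes E_i)\neq0$. Take $v$ in this intersection whose image in
$\Q(z)\otimes E_i/E_{i-1}$ is a non-zero constant. Then $Dv$ lies in
$M\cap(\Q(z)\otimes E_{i-1})=0$, that is,
\[
v'+\frac{Xv}{z}+\frac{Yv}{1-z}=0\;.
\]
So $v$ has no finite pole outside $0$ and $1$. A pole at $0$, $1$ or $\infty$
would make its leading coefficient an eigenvector of $X$, $Y$ or $X-Y$
respectively, with non-zero eigenvalue. These operators are nilpotent. Hence
$v$ is constant and $Xv=Yv=0$. We conclude by induction on $\dim E$, applied
to $E/\Q v$.
\end{proof}

The multiple polylogarithms are the power series
\[
\Li_\kk(z)=\sum_{0<n_1<\cdots<n_d}\frac{z^{n_d}}{n_1^{k_1}\cdots n_d^{k_d}}
\in\Q[[z]],\qquad \Li_\emptyset=1\;.
\]

\begin{nota}
For integers $a\geq e\geq1$ let $I(a,e)$ be the set of indices of weight at
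most $a$ and depth at most $e$, the empty index included. It has
$\sum_{i=0}^e\binom ai$ elements. Let $\cL(a,e)$ be the $\Q$-vector space with
basis the symbols $\Li_\kk$, $\kk\in I(a,e)$.
\end{nota}

We make $\cL(a,e)$ into a nilpotent triple by setting $X1=Y1=0$ and
\[
(X\Li_\kk,\;Y\Li_\kk)=
\begin{cases}
(\Li_{(k_1,\ldots,k_{d-1},k_d-1)},\;0)&\text{if }k_d>1,\\
(0,\;\Li_{(k_1,\ldots,k_{d-1})})&\text{if }k_d=1.
\end{cases}
\]
Termwise differentiation shows that $D$ corresponds to $z(1-z)\,d/dz$ on power
series.

\begin{lem}\label{socle}
A non-zero stable subspace of $\cL(a,e)$ contains $1$. If it is different from
$\Q\cdot1$ it also contains $\Li_1$. The series $\Li_\kk$ are linearly
independent over $\Q(z)$.
\end{lem}

\begin{proof}
The map $f\mapsto(Xf,Yf)$ is injective on the part of weight $j$ for $j\geq1$.
So a stable subspace containing an element of top weight $j\geq1$ contains one
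of top weight $j-1$. This gives the first two claims. By Lemma~\ref{constant}
the kernel of $\Q(z)\otimes\cL(a,e)\to\Q((z))$ comes from a stable subspace.
This subspace does not contain $1$, so it is zero.
\end{proof}

From now on we view the elements of $\Q[z]\otimes\cL(a,e)$ as power series.
The {\bf degree} of $\sum P_\kk\Li_\kk$ is the largest degree of the $P_\kk$.
The iterated integral shuffle product formula writes $\Li_\kk\Li_\lb$ as a
$\Z$-linear combination of multiple polylogarithms, and both weight and depth
are additive in it. In particular
\begin{equation}\label{shuffle}
\cL(a,e)\cdot\cL(a,e)\subset\cL(2a,2e)\;.
\end{equation}
The Leibniz rule and Lemma~\ref{socle} show that $X$ and $Y$ act as
derivations on such products.

\section{Multiple polylogarithms modulo $p$}
\label{sec:modp}

We now pass from multiple polylogarithms to finite multiple zeta values by
extracting a Taylor coefficient. Until the end of \S\ref{sec:forms} we fix
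$a\geq e\geq1$ and write
\[
\cL=\cL(a,e),\qquad m=\dim\cL,\qquad J=I(2a-1,2e-1)\;.
\]
Let $V\subset\cA$ be the $\Q$-span of the $\zeta_\cA(\kk)$ with $\kk\in J$. It
contains $1$. We write $[z^j]h$ for the coefficient of $z^j$ in $h$, and $d_t$
for the least common multiple of $1,\ldots,t$.

\begin{lem}\label{congruence}
Let $\kk=(k_1,\ldots,k_d)$ be an index and let $t\geq1$. For every prime $p>t$
we have
\begin{equation}\label{coefficient}
[z^{p-1}]\bigl(z^{t-1}\Li_\kk\bigr)\equiv
\sum_{i=0}^{d-1}c_i(\kk,t)\,\zeta_{<p}(k_1,\ldots,k_i)\pmod p\;,
\end{equation}
where
\[
c_i(\kk,t)=(-1)^{d-1-i}\sum_{1\leq s_{i+1}\leq\cdots\leq s_d=t}\
\prod_{j=i+1}^d(-s_j)^{-k_j}\;.
\]
These numbers satisfy $d_t^{|\kk|}c_i(\kk,t)\in\Z$ and $|c_i(\kk,t)|\leq t^d$.
\end{lem}

\begin{proof}
For the empty index both sides are zero. Otherwise let
$\kk^-=(k_1,\ldots,k_{d-1})$. Let $S_t(\kk)$ be the sum defining
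$\zeta_{<p}(\kk)$, restricted to $n_d<p-t$, with $S_t(\emptyset)=1$. The left
hand side of \eqref{coefficient} is $(p-t)^{-k_d}S_t(\kk^-)$. Sorting the
omitted terms by the value $n_d=p-s$ gives
\[
S_t(\kk)\equiv\zeta_{<p}(\kk)-\sum_{s=1}^t(-s)^{-k_d}S_s(\kk^-)\pmod p\;.
\]
Applying this repeatedly, starting with $S_t(\kk^-)$, we get
\eqref{coefficient}. The last two assertions are clear.
\end{proof}

\begin{defn}
For $h\in\Q[z]\otimes\cL(2a,2e)$ we put
\[
\ell(h)=\bigl([z^{p-1}]h\bmod p\bigr)_p\in\cA\;.
\]
\end{defn}

This makes sense because, for almost all $p$, the coefficients of
$z^0,\ldots,z^{p-1}$ in $h$ are $p$-integral. The map $\ell$ behaves like an
integral.

\begin{prop}\label{parts}
The map $\ell$ is $\Q$-linear with values in $V$, and
\begin{equation}\label{axioms}
\ell\bigl((z(1-z)h)'\bigr)=0\ \text{ for all }h,\qquad
\ell(1)=0,\qquad \ell(\Li_1)=-1\;.
\end{equation}
\end{prop}

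\begin{proof}
The values lie in $V$ by Lemma~\ref{congruence}. We have
\[
[z^{p-1}](z(1-z)h)'=p\,\bigl([z^{p-1}]h-[z^{p-2}]h\bigr)
\]
and $[z^{p-1}]\Li_1=1/(p-1)$, which gives \eqref{axioms}.
\end{proof}

\section{Non-degeneracy of the product pairing}
\label{sec:nondeg}

The subject of this section is the pairing $(F,G)\mapsto\ell(FG)$. We show
that it stays non-degenerate after composition with any linear functional on
$V$ which does not kill $1$.

\begin{prop}\label{nondeg}
Let $F\in\Q[z]\otimes\cL$ have degree at most $n$, and suppose that $F$ is not
a polynomial. Then $1$ belongs to the $\Q$-span of the elements
\[
\ell(z^tFg),\qquad 0\leq t\leq n+2m,\quad g\in\cL\;.
\]
\end{prop}

To prepare the proof, fix a linear map $\lambda:V\to\Q$ with $\lambda(1)=1$
and put $\varphi=\lambda\circ\ell$. The identities \eqref{axioms} hold for
$\varphi$. For $h\in\cL(2a,2e)$ define
\[
C(h)=\sum_{t\geq0}\varphi(z^th)\,z^{-t-1}\in K:=\Q((1/z)),\qquad
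\beta(h)=\varphi(h+Xh-Yh)\in\Q\;.
\]
Since $X\Li_1=0$ and $Y\Li_1=1$, we have
\begin{equation}\label{beta}
\beta(\Li_1)=-1\;.
\end{equation}

\begin{lem}\label{cauchy}
We have $z(1-z)\,C(h)'=(1-z)\,C(Xh)+z\,C(Yh)+\beta(h)$.
\end{lem}

\begin{proof}
The constant terms agree by the definition of $\beta$. For $t\geq0$, the
coefficient of $z^{-t-1}$ on the right minus that on the left is
\[
\varphi\bigl(z^t(1-z)Xh+z^{t+1}Yh+(t+1)z^th-(t+2)z^{t+1}h\bigr)\;.
\]
This equals $\varphi\bigl((z^{t+1}(1-z)h)'\bigr)$, which is zero by
\eqref{axioms}.
\end{proof}

The lemma lets us describe the $m^2$ series $C(\Li_\kk\Li_\lb)$ by a
connection of rank only $2m$. Let $\cL^*$ be the dual of $\cL$. On
$E=\cL\oplus\cL^*$ define
\begin{align*}
X(f,\mu)&=\bigl(Xf,\ g\mapsto\beta(fg)-\mu(Xg)\bigr),\\
Y(f,\mu)&=\bigl(Yf,\ g\mapsto\beta(fg)-\mu(Yg)\bigr).
\end{align*}
The subspace $\cL^*$ is stable, and it and the quotient $\cL$ are nilpotent
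triples. So $E$ is a nilpotent triple. Let
\[
\iota:K\otimes E\to K\otimes\cL^*
\]
be the $K$-linear map given on $E$ by $\iota(f,\mu)(g)=C(fg)+\mu(g)$. It is
the identity on $K\otimes\cL^*$. On this last space the operator $D$ is
\[
(Dy)(g)=z(1-z)\,y(g)'-(1-z)\,y(Xg)-z\,y(Yg)\;.
\]

\begin{lem}\label{horizontal}
We have $D\circ\iota=\iota\circ D$.
\end{lem}

\begin{proof}
By the Leibniz rule it is enough to check this on $(f,\mu)\in E$. Apply
Lemma~\ref{cauchy} to $h=fg$, and use that $X$ and $Y$ are derivations. We find
\begin{align*}
(D\iota(f,\mu))(g)={}&(1-z)\bigl(C(Xf\cdot g)+\beta(fg)-\mu(Xg)\bigr)\\
&+z\bigl(C(Yf\cdot g)+\beta(fg)-\mu(Yg)\bigr)\;,
\end{align*}
and this is $(\iota D(f,\mu))(g)$.
\end{proof}

\begin{lem}\label{large}
Let $E'\subset E$ be a stable subspace whose projection $W$ to $\cL$ is not
contained in $\Q\cdot1$. Then $E'=W\oplus\cL^*$.
\end{lem}

\begin{proof}
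By Lemma~\ref{socle} the space $W$ contains $\Li_1$, so $E'$ contains an
element $(\Li_1,\mu)$. Put $U=E'\cap\cL^*$. Then $X(\Li_1,\mu)$ belongs to
$U$, and by \eqref{beta} it takes the value $-1$ at $g=1$. Thus the
annihilator of $U$ in $\cL$ does not contain $1$. This annihilator is stable,
so it is zero by Lemma~\ref{socle}. Hence $U=\cL^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nondeg}]
Suppose that the conclusion fails. We can then choose $\lambda$ so that
\begin{equation}\label{orthogonal}
\varphi(z^tFg)=0\qquad(0\leq t\leq n+2m,\ g\in\cL)\;.
\end{equation}
By the definition of $C$,
\[
\iota(F,0)(g)=R(g)+\sum_{t\geq0}\varphi(z^tFg)\,z^{-t-1}
\]
for some $R\in\Q[z]\otimes\cL^*$ of degree less than $n$. Put
$v=(F,-R)\in\Q[z]\otimes E$. For a vector with entries in $K$, let $\deg$
denote the largest exponent of $z$ which occurs. Then $\deg v\leq n$, while
$\deg\iota(v)\leq-n-2m-2$ by \eqref{orthogonal}. Using Lemma~\ref{horizontal}
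we get
\begin{equation}\label{degrees}
\deg D^jv\leq n+j,\qquad \deg\iota(D^jv)\leq j-n-2m-2\;.
\end{equation}

By Lemma~\ref{constant}, the $\Q(z)$-span of all the $D^jv$ is
$\Q(z)\otimes E'$ with $E'$ stable. As $F$ is not a polynomial,
Lemma~\ref{large} gives $E'=W\oplus\cL^*$. Put $r=\dim E'\leq2m$. The vectors
$v,Dv,\ldots,D^{r-1}v$ form a basis of $\Q(z)\otimes E'$. Their determinant
$\Delta$ with respect to a basis of $E'$ is therefore a non-zero polynomial.

Now apply to these vectors the $K$-linear map
\[
(f,\mu)\mapsto\bigl(f,\iota(f,\mu)\bigr)
\]
of $K\otimes(W\oplus\cL^*)$. It is block triangular with identity blocks on
the diagonal, so it does not change $\Delta$. We bound the $r-m\leq m$
coordinates in $W$ by the first inequality of \eqref{degrees}, and the $m$
coordinates in $\cL^*$ by the second. This gives
\[
\deg\Delta\leq mn-m(n+2m+2)+\frac{r(r-1)}2\leq-3m\;,
\]
which is impossible for a non-zero polynomial.
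\end{proof}

\section{Construction of the linear forms}
\label{sec:forms}

Our next task is to build the auxiliary function and to estimate the linear
forms which it produces. The parameter $N$ tends to infinity with $a$ and $e$
fixed. We use the prime number theorem in the form $\log d_t=t+o(t)$. We also
use Siegel's lemma \cite[\S2.9]{BG}: a system of $N$ homogeneous linear
equations in $U>N$ unknowns, with integer coefficients of absolute value at
most $B$, where $B\geq1$, has a non-zero integer solution with entries of
absolute value at most $(UB)^{N/(U-N)}$.

Put
\begin{equation}\label{parameters}
n=\Bigl\lceil\frac{\sqrt m+2}{2m}\,N\Bigr\rceil,\qquad T=2n+2m+1\;.
\end{equation}
Since $m\geq2$, we have $n<N$ for large $N$.

\begin{lem}\label{auxiliary}
For large $N$ there is a series $F=\sum_{\kk\in I(a,e)}P_\kk\Li_\kk$ which is
divisible by $z^N$ and is not a polynomial, where the $P_\kk\in\Z[z]$ have
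degree at most $n$ and coefficients of absolute value at most
\[
\exp\Bigl(\frac{2aN}{\sqrt m}+o(N)\Bigr)\;.
\]
\end{lem}

\begin{proof}
The Taylor coefficients of each $\Li_\kk$ lie between $0$ and $1$. Indeed, for
$j\geq1$,
\[
[z^j]\Li_\kk\leq\frac1j\prod_{i=1}^{j-1}\Bigl(1+\frac1i\Bigr)=1\;.
\]
For $j<N$ they become integers after multiplication by $d_N^a$. So
divisibility by $z^N$ is a system of $N$ equations in $U=m(n+1)$ unknowns, with
$B=d_N^a$. We have $U-N\geq N\sqrt m/2$, and Siegel's lemma gives the stated
bound. By Lemma~\ref{socle} the series $F$ is non-zero, and if it were a
polynomial it would equal $P_\emptyset$. This is impossible because $n<N$.
\end{proof}

\begin{prop}\label{forms}
For large $N$ there is a finite set $S_N\subset\Z^J$ with the following
properties.
\begin{enumerate}
\item\label{size} The entries of the vectors in $S_N$ have absolute value at
most
\[
\exp\Bigl(\frac{4a(\sqrt m+1)}{m}\,N+o(N)\Bigr)\;.
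\]
\item\label{vanish} For $u\in S_N$ and every prime $p$ with $T<p\leq N$,
\[
\sum_{\kk\in J}u_\kk\,\zeta_{<p}(\kk)\equiv0\pmod p\;.
\]
\item\label{span} The $\Q$-span of the elements
$\sum_{\kk\in J}u_\kk\,\zeta_\cA(\kk)$, $u\in S_N$, contains $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $F$ as in Lemma~\ref{auxiliary}. Let $0\leq t\leq n+2m$ and
$\lb\in I(a,e)$. The shuffle product formula writes $z^tF\Li_\lb$ as a
$\Z$-linear combination of the series $z^{s-1}\Li_\kk$, with $1\leq s\leq T$
and $\kk\in I(2a,2e)$. Substitute \eqref{coefficient} in each term and multiply
by $d_T^{2a}$. We obtain a vector $u\in\Z^J$ such that
\begin{equation}\label{formcong}
d_T^{2a}\,[z^{p-1}]\bigl(z^tF\Li_\lb\bigr)\equiv
\sum_{\kk\in J}u_\kk\,\zeta_{<p}(\kk)\pmod p
\end{equation}
for all primes $p>T$. Let $S_N$ be the set of these vectors.

The shuffle coefficients are bounded independently of $N$. The number of terms
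and the numbers $c_i(\kk,s)$ are bounded by a fixed power of $N$. So
$|u_\kk|\leq e^H$ with
\[
H=\frac{2aN}{\sqrt m}+2aT+o(N)
=\Bigl(\frac{2a}{\sqrt m}+\frac{2a(\sqrt m+2)}{m}\Bigr)N+o(N)\;,
\]
which is \eqref{size}. For $p\leq N$ the left hand side of \eqref{formcong} is
zero, which is \eqref{vanish}. Finally \eqref{formcong} shows that
$\sum u_\kk\zeta_\cA(\kk)=d_T^{2a}\,\ell(z^tF\Li_\lb)$, so \eqref{span} follows
from Proposition~\ref{nondeg}.
\end{proof}

\section{The lower bounds}
\label{sec:final}

We can now prove the main theorem and draw its consequences, first for finite
and then for $p$-adic multiple zeta values. The {\bf upper density} of a set
$\cP$ of primes is
\[
\limsup_{N\to\infty}\frac1N\sum_{p\in\cP,\ p\leq N}\log p\;.
\]
It equals the usual upper natural density of $\cP$ among the primes. We write
$\cA_\cP$ for the quotient $\prod_{p\in\cP}\F_p/\bigoplus_{p\in\cP}\F_p$ of
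$\cA$.

\begin{thm}\label{main}
Let $\cP$ be a set of primes of upper density $\eta>0$, and let $a\geq e\geq1$.
The finite multiple zeta values of weight less than $2a$ and depth less than
$2e$, including $1$, span a $\Q$-subspace of $\cA_\cP$ of dimension at least
\[
\frac{\eta}{5a}\Biggl(\sum_{i=0}^e\binom ai\Biggr)^{1/2}.
\]
In particular, for $w\geq1$ those of weight at most $w$ span a subspace of
dimension at least $\eta\,2^{w/4}/(3w)$.
\end{thm}

\begin{proof}
We use the notation of \S\ref{sec:modp}. Let $\delta\geq1$ be the dimension in
question. The subgroup of $\cA_\cP$ generated by the $\zeta_\cA(\kk)$,
$\kk\in J$, is free of rank $\delta$. Choose a basis and represent it by
vectors $\xi(p)\in\F_p^\delta$, $p\in\cP$. Let $b_\kk\in\Z^\delta$ be the
coordinate vector of $\zeta_\cA(\kk)$. Since $J$ is finite, there is a constant
$p_0$ such that
\begin{equation}\label{basis}
\zeta_{<p}(\kk)\equiv b_\kk\cdot\xi(p)\pmod p
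\qquad(\kk\in J,\ p\in\cP,\ p>p_0)\;.
\end{equation}
None of these choices depends on $N$.

Take $N$ so large that Proposition~\ref{forms} applies and $T>p_0$. For
$u\in S_N$ put $b(u)=\sum_\kk u_\kk b_\kk\in\Z^\delta$. By property
\eqref{span}, the vector $b_\emptyset$ lies in the $\Q$-span of the $b(u)$.
Choose a basis $b(u_1),\ldots,b(u_r)$ of this span, and let $Q$ be a non-zero
$r\times r$ minor of the matrix with these rows. By Cramer's rule,
$Qb_\emptyset$ is a $\Z$-linear combination of the $b(u_i)$.

Let $p\in\cP$ with $T<p\leq N$. Property \eqref{vanish} and \eqref{basis} give
$b(u_i)\cdot\xi(p)=0$ for all $i$, whereas $b_\emptyset\cdot\xi(p)=1$. Hence $p$
divides $Q$. Since $r\leq\delta$, property \eqref{size} now yields
\[
\sum_{p\in\cP,\ T<p\leq N}\log p\ \leq\ \log|Q|\ \leq\
\delta\,\frac{4a(\sqrt m+1)}{m}\,N+o(N)\;.
\]
The primes up to $T$ contribute at most $T+o(N)$ to $\sum\log p$. Dividing by
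$N$, and using \eqref{parameters} and $\delta\geq1$, we obtain
\[
\eta\ \leq\ \delta\,\frac{4a(\sqrt m+1)+\sqrt m+2}{m}\;.
\]
We want $\delta\geq\eta\sqrt m/(5a)$. This is trivial if $\sqrt m\leq5a$. If
$\sqrt m>5a$, then $a\geq2$ and $(a-1)\sqrt m\geq4a+2$. The numerator above is
then at most $5a\sqrt m$, as required.

For the last assertion take $a=e=\lceil w/2\rceil$, so that $m=2^a$ and
$2a-1\leq w$. We have $5a\leq3w$ for $w\geq5$. For $w\leq4$ the claimed bound
is less than $1$.
\end{proof}

For example, more than $10^5$ of the finite multiple zeta values of weight at
most $100$ are linearly independent. We next consider a single weight, as in
\eqref{zagier}.

\begin{cor}\label{window}
\begin{enumerate}
\item\label{dens} For $w\geq1$, the primes $p$ such that
$\zeta_{<p}(\kk)\equiv0\pmod p$ whenever $1\leq|\kk|\leq w$ have upper density
at most $3w\,2^{-w/4}$.
\item\label{win} There is a constant $c>0$ such that, for all $w\geq23$,
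\[
\max_{w-23<j\leq w}\dim\cZ_j\ \geq\ c\,\frac{2^{w/4}}{w^2}\;.
\]
\end{enumerate}
\end{cor}

\begin{proof}
If the set of primes in \eqref{dens} is infinite, the values of weight at most
$w$ span a line over it. So \eqref{dens} follows from Theorem~\ref{main}.

With $a=e=12$, the same argument shows that the primes at which all values of
weights $1,\ldots,23$ vanish have upper density at most $60/64$. So there is an
index $\kk_0$ of weight $g$, with $1\leq g\leq23$, for which the set
\[
\cP=\{p\mid\zeta_{<p}(\kk_0)\not\equiv0\bmod p\}
\]
has upper density $\eta>0$. Let $\delta_j$ be the dimension of the image of
$\cZ_j$ in $\cA_\cP$. The element $\zeta_\cA(\kk_0)$ is invertible in
$\cA_\cP$. By the series shuffle product formula, multiplication by it maps
$\cZ_j$ into $\cZ_{j+g}$. Thus $\delta_j\leq\delta_{j+g}$, and the largest of
$\delta_0,\ldots,\delta_w$ occurs for some $j>w-23$. By Theorem~\ref{main} it
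is at least $\eta\,2^{w/4}/(3w(w+1))$.
\end{proof}

In low weight, finite multiple zeta values are polynomials in the elements
$(B_{p-k}\bmod p)_p$ formed from Bernoulli numbers. For odd $k\geq3$ such an
element is, up to sign, a value of weight $k$ and depth two~\cite{KZ}. The
following shows that no description of this kind holds in all weights.

\begin{cor}\label{depth}
Fix $d\geq1$. For every large $w$ there is an index $\kk$ with $|\kk|\leq w$
such that $\zeta_\cA(\kk)$ is not a $\Q$-linear combination of products, of
total weight at most $w$, of finite multiple zeta values of depth at most $d$.
In particular, the graded algebra $\bigoplus_w\cZ_w$ is not finitely generated.
\end{cor}

\begin{proof}
The number $n_j$ of indices of weight $j$ and depth at most $d$ is
$O(j^{d-1})$. The products in question are counted by the series
$\prod_{j\geq1}(1-x^j)^{-n_j}$, which converges for $|x|<1$. So there are
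$e^{o(w)}$ products of total weight at most $w$, and we compare this with
Theorem~\ref{main}.
\end{proof}

We return to $p$-adic multiple zeta values. For $w\geq1$ let
\[
\mathcal{Y}_w\subset\prod_p\Q_p\Big/\bigoplus_p\Q_p
\]
be the $\Q$-span of the families $(\zeta_p(\kk))_p$, where $|\kk|=w$ and
$k_d>1$, and put $\mathcal{Y}_0=\Q$. The relations defining $\mathcal{Y}_w$ are
exactly the rational linear relations in weight $w$ which hold for almost all
$p$.

We need three known facts. Let $\Phi_\KZ^p(A,B)$ be the $p$-adic Drinfeld
associator and $\Phi_\De^p(A,B)$ its variant due to Deligne, both normalized as
in~\cite{F2}.
\begin{itemize}
\item The series $\Phi_\KZ^p$ is group-like. Each $\zeta_p(\kk)$ is, up to
sign, one of its coefficients. Each coefficient of degree $w\geq1$ is a
rational linear combination, independent of $p$, of the $\zeta_p(\kk)$ of
weight $w$ \cite{F1}.
\item The two series are related by \cite[Theorem~2.8]{F2}
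\begin{equation}\label{deligne}
\Phi_\KZ^p(A,B)=\Phi_\De^p(A,B)\,
\Phi_\KZ^p\Bigl(\frac Ap,\ (\Phi_\De^p)^{-1}\frac Bp\,\Phi_\De^p\Bigr)\;.
\end{equation}
\item Each coefficient of $\Phi_\De^p$ lies in $\Z_p$ for almost all $p$
\cite{AHY,C}. For each index $\kk$ there is a polynomial over $\Q$ in these
coefficients, homogeneous of weight $|\kk|$ and independent of $p$, which is
congruent to $\zeta_{<p}(\kk)$ modulo $p$ for almost all $p$ \cite{AHY,J}.
\end{itemize}

\begin{cor}\label{padic}
We have $\dim\mathcal{Y}_w\geq\dim\cZ_w$. Hence, for $w\geq1$,
\[
\dim\mathcal{Y}_0+\cdots+\dim\mathcal{Y}_w\ \geq\ \frac{2^{w/4}}{3w}\;,
\]
and Corollary~\ref{window}\,\eqref{win} holds with $\mathcal{Y}_j$ in place of
$\cZ_j$. The primes $p$ for which all $p$-adic multiple zeta values of positive
weight at most $w$ vanish have upper density at most $3w\,2^{-w/4}$.
\end{cor}

\begin{proof}
Put $\Psi(A,B)=\Phi_\KZ^p(A/p,B/p)$, and let a subscript $j$ denote the part of
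degree $j$. For $j\geq1$, equation \eqref{deligne} gives
\[
(p^j-1)\Psi_j=(\Phi_\De^p)_j+R_j\;.
\]
Here the coefficients of $R_j$ are polynomials over $\Z$, independent of $p$
and homogeneous of weight $j$, in the coefficients of $\Psi$ and $\Phi_\De^p$
of lower degree.

Induction on $j$ shows two things for almost all $p$. First, $\Psi_j$ is
$p$-integral. Second, the coefficients of $(\Phi_\De^p)_j$ are congruent modulo
$p$ to fixed homogeneous polynomials of weight $j$ in the coefficients of
$\Psi$. As $\Psi$ is group-like, any such polynomial is a fixed linear
combination of the coefficients of $\Psi_j$.

Thus $(y_p)_p\mapsto(p^{-w}y_p\bmod p)_p$ is a well defined $\Q$-linear map
$\mathcal{Y}_w\to\cA$, and by the third fact its image contains $\cZ_w$. All
the assertions now follow from Theorem~\ref{main} and Corollary~\ref{window}.
\end{proof}

The exponent $1/4$ comes from two losses. Siegel's lemma yields only the square
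root of the number of functions, and the multiplication by $\cL$ in
Proposition~\ref{nondeg} doubles the weight. The second loss cannot be removed
altogether, since that would give the growth rate $\sqrt2$, which exceeds the
proven upper bound $1.3247\ldots$. The argument does not single out any
particular index, and it leaves open the conjecture \eqref{zagier} as well as
the directness of the sum of the spaces $\cZ_w$ in $\cA$.

\end{document}
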